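\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\title[Long lattice point correlations]{Random waves on $\T^3$: an asymptotic formula for long lattice point correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the $\ell$-tuples of lattice points on the sphere $|\mu|^2=m$ in $\Z^3$ that have a prescribed sum. For every $\ell$ above an absolute constant, we prove the Hardy--Littlewood asymptotic formula as $m$ tends to infinity through squarefree values. This determines the high moments of the covariance function of arithmetic random waves on $\T^3$. We also prove the sharp $L^p$ bound for the corresponding eigenfunctions, with no $m^\eps$ loss, when $p$ is large. The proofs use Linnik's rotations as an amplifier. They rely on two recent theorems of OpenAI: Vojta's height inequality and a zero-free half-plane for Dirichlet $L$-functions.
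\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Correlations of lattice points on spheres}
Call a positive integer $m$ \emph{admissible} if it is squarefree and $m\not\equiv7\pmod 8$. Throughout, $m$ is admissible and
\[
R=\sqrt m,\qquad \cE=\{\mu\in\Z^3:|\mu|^2=m\},\qquad \cN=|\cE|.
\]
By the theorems of Gauss and Siegel, $\cN=R^{1+o(1)}$. The functions $e(\mu\cdot x)=e^{2\pi i\mu\cdot x}$ with $\mu\in\cE$ span the Laplace eigenspace of $\T^3=\R^3/\Z^3$ with eigenvalue $4\pi^2m$. The Gaussian field on this space, known as the arithmetic random wave, has covariance function
\[
r(x)=\frac1\cN\sum_{\mu\in\cE}e(\mu\cdot x).
\]
An {\bf $\ell$-correlation} is a tuple in $\cE^\ell$ with sum zero. It is {\bf non-degenerate} if no nonempty proper subsum vanishes. We write $\mathcal C_m(\ell)$ for the set of $\ell$-correlations and $\mathcal X_m(\ell)$ for the non-degenerate ones. Then
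\[
\int_{\T^3}r(x)^\ell\,dx=\frac{|\mathcal C_m(\ell)|}{\cN^\ell}.
\]
These moments govern the fluctuations of the nodal set of the random wave \cite{KKW,BM}.

\subsection{Prior work on this problem}
In their study of the nodal area, Benatar and Maffucci \cite{BM} asked for the size of $\mathcal C_m(\ell)$ and $\mathcal X_m(\ell)$. For even $\ell\ge8$ they proved
\[
\cN^{\ell-3-o(1)}\ll|\mathcal X_m(\ell)|\ll\cN^{\ell-7/3+o(1)}.
\]
Mudgal \cite{Mu} lowered the upper exponent, leaving a power of $\cN$ between the two bounds. For the same question on circles see Bombieri and Bourgain \cite{BB}, and for dimensions $d\ge4$ see Cherubini and Laaksonen \cite{CL}.

Dimension three lies just outside the reach of the circle method. On the minor arcs, Kloosterman's refinement bounds the exponential sum over a sphere in $\Z^d$ by $R^{(d-1)/2+\eps}$ (see \cite{BD1}). For $d=3$ this is the trivial bound, so it gives no asymptotic formula however large $\ell$ is.

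The problem is closely tied to Bourgain's conjecture \cite{Bo} that eigenfunctions on $\T^3$ satisfy $\|f\|_p\ll R^{1/2-3/p+\eps}\|f\|_2$ for $p\ge6$. Decoupling \cite{BD2} gives the expected bound $R^\eps$ only for $p\le4$. Sharp bounds without the factor $R^\eps$ were recently obtained by Pezzi \cite{Pe} on $\T^d$ for $d\ge5$ and $p>2d/(d-4)$. Zhang and Zhang \cite{ZZ} obtained them on $\T^2$ for all finite $p$, using Vojta's height inequality.

\subsection{Statement of main results}
For $q\ge1$ and $a\in\Z^3$, consider the proportion of solutions of $|u|^2\equiv m\pmod{q^j}$ that satisfy $u\equiv a\pmod q$. Let $\sigma_m(a;q)$ be its limit as $j\to\infty$. Put
\[
\widehat\sigma_m(b/q)=\sum_{a\bmod q}\sigma_m(a;q)\,e(a\cdot b/q),\qquad
\widehat\sigma_\infty(\beta)=\frac{\sin2\pi|\beta|}{2\pi|\beta|}.
\]
The {\bf singular series} and {\bf singular integral} are
\[
\mathfrak S_\ell(m,h)=\sum_{x\in\Q^3/\Z^3}\widehat\sigma_m(x)^\ell e(-h\cdot x),\qquad
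\mathfrak J_\ell(y)=\int_{\R^3}\widehat\sigma_\infty(\beta)^\ell e(-y\cdot\beta)\,d\beta.
\]
Both converge absolutely for $\ell\ge9$. The function $\mathfrak J_\ell$ is the density of a sum of $\ell$ independent uniform unit vectors, and it is positive for $|y|<\ell$. If $h$ is a sum of $\ell$ points of $\cE$, then
\begin{equation}\label{parity}
\begin{cases}
h_1+h_2+h_3\equiv\ell m\pmod2&\text{if }m\equiv1,2\pmod4,\\
h_1\equiv h_2\equiv h_3\equiv\ell\pmod2&\text{if }m\equiv3\pmod8.
\end{cases}
\end{equation}
For large $m$ we abbreviate $\cL=\exp(\log m/\log\log m)$.

\begin{thm}\label{main}
There are absolute constants $\ell_0$ and $c>0$ with the following property. Fix $\ell\ge\ell_0$. As $m\to\infty$ through admissible values, uniformly in $h\in\Z^3$,
\[
\#\{(\mu_1,\dots,\mu_\ell)\in\cE^\ell:\mu_1+\dots+\mu_\ell=h\}
=\frac{\cN^\ell}{m^{3/2}}\Big[\mathfrak S_\ell(m,h)\,\mathfrak J_\ell(h/R)+O_\ell(\cL^{-c})\Big].
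\]
Moreover $1\le\mathfrak S_\ell(m,h)\le9$ whenever \eqref{parity} holds.
\end{thm}

In particular, for large $m$, every $h$ that satisfies \eqref{parity} and $|h|\le(\ell-1)R$ is a sum of $\ell$ points of $\cE$. The case $h=0$ answers the question of \cite{BM} for long correlations and squarefree $m$.

\begin{cor}[Long correlations]\label{longcor}
Fix $\ell\ge\ell_0$. If $\ell m$ is odd then $\mathcal C_m(\ell)$ is empty. As $m\to\infty$ through admissible values with $\ell m$ even,
\[
|\mathcal X_m(\ell)|\sim|\mathcal C_m(\ell)|\sim\mathfrak S_\ell(m,0)\,\mathfrak J_\ell(0)\,\frac{\cN^\ell}{m^{3/2}}.
\]
\end{cor}

Our second theorem allows arbitrary coefficients.

\begin{thm}\label{Lp}
There are absolute constants $p_0$ and $C$ such that, for all admissible $m$, all $p\ge p_0$ and all eigenfunctions $f$ on $\T^3$ with eigenvalue $4\pi^2m$,
\[
\|f\|_p\le C\,\cN^{1/2}m^{-3/(2p)}\|f\|_2.
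\]
\end{thm}

The bound is attained up to a constant, for every $m$, by $f=r$. Indeed $\|r\|_2=\cN^{-1/2}$, and $r(x)\ge1/2$ for $|x|\le1/(13R)$.

Both theorems rest on the next two propositions. Let $\|x\|$ be the distance from $x$ to the nearest integer point, and define the {\bf height} of $x\in\R^3$ by
\[
H(x)=\min_{g\in\Z,\ g\ge1}\big(g+R\|gx\|\big).
\]
The points of small height form the major arcs.

\begin{prop}[Minor arcs]\label{minor}
There is an absolute $c>0$ such that $|r(x)|\ll H(x)^{-1/3}+\cL^{-c}$ for all $x$ and all large $m$.
\end{prop}

\begin{prop}[Large values]\label{large}
There is an absolute $C_0$ such that every eigenfunction $f$ with eigenvalue $4\pi^2m$ and $\|f\|_2=\cN^{-1/2}$ satisfies
\[
\operatorname{meas}\{x\in\T^3:|f(x)|\ge\lambda\}\ll\lambda^{-C_0}R^{-3}\qquad(0<\lambda\le1).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{Lp}]
Normalise $f$ as in Proposition \ref{large}, so that $|f|\le1$. Integrating over $\lambda$ gives $\int|f|^p\le\int|f|^{C_0+1}\ll R^{-3}$ for $p\ge p_0:=C_0+1$.
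\end{proof}

{\bf Remark.} We quote two results from recent preprints of OpenAI, as Theorems \ref{qrh} and \ref{vojta}, and do not reprove them. All the results above depend on both. The constants $\ell_0$ and $p_0$ could be computed from the proof and are very large. One expects that $\ell_0=7$ and any $p_0>6$ will do, but we do not prove this. The implied constants are ineffective.

\subsection{Outline of the paper}
Section \ref{secprelim} collects facts about $\cE$. In Section \ref{secmain} we derive Propositions \ref{minor} and \ref{large}, and then Theorem \ref{main}, from a single mean square estimate, Proposition \ref{amp}. The proof of that estimate has three steps, which we present in reverse order.

In Appendix \ref{sectangent} we use Vojta's inequality to bound the number of integer points on a variety by the number of lattice points on its tangent spaces. The link between Vojta's inequality and common divisors comes from Silverman \cite{Si}. The use of fibre powers to gain uniformity comes from Caporaso, Harris and Mazur \cite{CHM}, and it appears in ultraproduct form in \cite{ZZ}.

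For correlations, the tangent spaces lead to a problem about tubes around closed geodesics of $\T^3$. We solve it in Section \ref{secgeo}, and obtain an estimate for each residue class of $\cE$ to a small modulus. This estimate loses a factor $R^\eps$, which would swamp the saving $\cL^{-c}$ in Proposition \ref{minor}.

Section \ref{secamp} removes the loss by a tensor power argument. We multiply the values of a function along one of Linnik's trajectories on $\cE$ (see \cite{EMV}), and apply the lossy estimate to the product. Rotations of this kind also serve as an amplifier in the work of Venkatesh \cite{Ve}. The main point here is that the frequencies in the product rarely coincide.

\vspace{0.3cm}
{\bf Notation.} We write $|x|$ for the Euclidean norm, $\mathbb B(t)$ for the closed ball of radius $t$ about the origin, and $\E$ for an average or expectation. Implied constants may depend on $\ell$ and on $\eps>0$, which is arbitrarily small and may change from line to line. We assume that $m$ is large, since Proposition \ref{large} is trivial for bounded $m$. A fraction $b/g$ with $b\in\Z^3$ is \emph{reduced} if $\gcd(b_1,b_2,b_3,g)=1$.

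\section{Lattice points on spheres and rotations}\label{secprelim}
\subsection{Preliminary results}
Since $m$ is squarefree, each $\mu\in\cE$ is primitive. Hence the plane lattice
\[
T_\mu=\{t\in\Z^3:t\cdot\mu=0\}
\]
has covolume $R$. Its dual is $\pi_\mu\Z^3$, where $\pi_\mu$ is the orthogonal projection onto $\mu^\perp$. Every plane contains $O(R^\eps)$ points of $\cE$; see \cite[Section 2.1]{BM}.

The definition of the height gives
\begin{equation}\label{Hmult}
H(x\pm y)\le H(x)H(y),\qquad H(\gamma x)\le nH(x),
\end{equation}
where $\gamma\in SO_3(\Q)$ and $n\gamma$ is integral. A $1/R$-separated subset of $\T^3$ contains
\begin{equation}\label{Hcount}
\ll\sum_{g\le Y}g^3(1+Y/g)^3\ll Y^4
\end{equation}
points of height at most $Y$.

\begin{lemma}\label{axis}
Let $Y\ge1$ and $H(x)>20Y^6$. There is a primitive $u\in\Z^3$ with the following property. If $\gamma,\gamma'\in SO_3(\Q)$ have a common denominator $n\le Y$, and $H(\gamma x-\gamma'x)\le Y$, then $\gamma u=\gamma'u$.
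\end{lemma}
\begin{proof}
Consider the vectors $a\in\Z^3$ with $|a|\le2Y^2$ and $\|a\cdot x\|\le Y^2/R$. Suppose three of them have determinant $\Delta\ne0$. Then $|\Delta|\le8Y^6$, and Cramer's rule gives $\|\Delta x\|\le12Y^6/R$, contrary to the hypothesis. So all these vectors are orthogonal to some primitive $u$. Now choose $g\le Y$ with $\|g(\gamma-\gamma')x\|\le Y/R$. The rows of $gn(\gamma-\gamma')$ are vectors of the above kind.
\end{proof}

\subsection{Equidistribution of lattice points}
All $p$-adic solutions of $|u|^2=m$ are primitive. By Hensel's lemma, $\sigma_m(\,\cdot\,;q)$ is supported on primitive classes, depends only on $m$ modulo $8q$, and is $O(q^{-2+\eps})$. If $(q,2m)=1$, it is the uniform measure on the $q^{2+o(1)}$ solutions modulo $q$. For reduced $b/g$ we have
\begin{equation}\label{gauss}
\widehat\sigma_m(b/g)\ll g^{-1/2+\eps}.
\end{equation}
Indeed, Parseval's identity gives $\sum_{b\bmod g}|\widehat\sigma_m(b/g)|^2\ll g^{1+\eps}$. The summand is invariant under $\prod_pSO_3(\Z_p)$, and the orbit of a primitive class has $\gg g^{2-\eps}$ elements.

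We use Duke's theorem in the following form. Here $\|f\|_{\rm Lip}$ is the sum of the supremum norm and the Lipschitz constant.

\begin{thm}[\cite{Iw,Du,DSP}]\label{duke}
There is an absolute $\delta\in(0,1/100)$ such that, for $q\le R^\delta$, $a\in\Z^3$ and every Lipschitz function $f$ on the unit sphere,
\[
\frac1\cN\sum_{\substack{\mu\in\cE\\ \mu\equiv a\bmod q}}f(\mu/R)
=\sigma_m(a;q)\int_{S^2}f(z)\frac{dz}{4\pi}+O\big(R^{-10\delta}\|f\|_{\rm Lip}\big).
\]
\end{thm}

The polynomial uniformity is discussed in \cite[Section 11]{EMV}, and we recall where it comes from. If $f$ is a spherical harmonic of degree $\nu$, the sum is a normalised coefficient of a theta series of weight $\nu+3/2$ and level $4q^2$. The Eisenstein part gives the main term. Unary theta series contribute nothing, because $m>4q^2$ is squarefree. The bound of Iwaniec and Duke is polynomial in the weight and the level, and leaves an error $O\big((q(\nu+1))^{O(1)}m^{-1/28+\eps}\|f\|_\infty\big)$. A general $f$ is within $O(\|f\|_{\rm Lip}/\nu)$ of a polynomial of degree $\nu$.

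From now on we fix $\delta$ and put
\[
D=R^{\delta/10^5}.
\]
Suppose that $b/g$ is reduced and $g+gR|\beta|\le R^\delta$. Summing Theorem \ref{duke} over the classes modulo $g$ gives
\begin{equation}\label{major}
r(b/g+\beta)=\widehat\sigma_m(b/g)\,\widehat\sigma_\infty(R\beta)+O(R^{-7\delta}).
\end{equation}
Together with \eqref{gauss}, this shows that
\begin{equation}\label{majorbound}
|r(x)|\ll H(x)^{-1/3}\qquad\text{if }H(x)\le R^\delta.
\end{equation}

\subsection{Linnik's rotations}
An odd prime $p$ is \emph{split} if $-m$ is a nonzero square modulo $p$. Let $\cP(Q)$ be the set of split primes in $(Q,2Q]$.

\begin{thm}[OpenAI \cite{O1}]\label{qrh}
No Dirichlet $L$-function has a zero with $\operatorname{Re}s>7/8$.
\end{thm}

Let $\chi$ be the quadratic character of $\Q(\sqrt{-m})$. The explicit formula then gives $\sum_{n\le x}\chi(n)\Lambda(n)\ll x^{7/8}\log^2(mx)$. Hence
\begin{equation}\label{split}
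|\cP(Q)|\ge\frac Q{3\log Q}\qquad\text{for }Q\ge(\log m)^{20}.
\end{equation}
This is our only use of Theorem \ref{qrh}.

For an odd prime $p$, let $\Gamma_p$ be the set of matrices in $SO_3(\Q)$ with least denominator $p$. We recall its classical description (compare \cite{EMV}). The set $\Gamma_p$ is closed under inversion and has $24(p+1)$ elements. Each element is conjugation by a quaternion in $\Z^4$ of norm $p$, $2p$ or $4p$. For $\gamma\in\Gamma_p$, the rows of $p\gamma$ span an isotropic line modulo $p$, and each of the $p+1$ isotropic lines arises from $24$ rotations.

Thus $\gamma u$ is integral exactly when $u\in\Z^3$ is orthogonal modulo $p$ to the line of $\gamma$. A plane contains at most two isotropic lines, so
\begin{equation}\label{48}
\#\{\gamma\in\Gamma_p:\gamma u\in\Z^3\}\le48\qquad\text{for }u\in\Z^3\setminus p\Z^3.
\end{equation}
Equality holds when $u\in\cE$ and $p$ is split. A {\bf $p$-step} from $\mu\in\cE$ is a rotation chosen uniformly from these $48$.

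Given split primes $p_1,\dots,p_n$, the associated {\bf walk} starts from a uniform point $\mu_0\in\cE$. It continues by $\mu_i=\gamma_i\mu_{i-1}$, where $\gamma_i$ is a $p_i$-step from $\mu_{i-1}$. Every trajectory has probability $48^{-n}/\cN$. Read backwards, the walk is therefore the walk associated with $p_n,\dots,p_1$, and its rotations are $\gamma_n^{-1},\dots,\gamma_1^{-1}$. In particular each $\mu_i$ is uniform. Whether a given sequence of rotations can occur depends only on $\mu_0$ modulo $p_1\cdots p_n$.

\begin{lemma}\label{fresh}
Let $q=q_0p_1\cdots p_n\le R^\delta$ be coprime to $2m$. The law of $(\mu_0\bmod q_0,\gamma_1,\dots,\gamma_n)$ is at most twice a probability law with the following property. Whenever $p_i\nmid q_0p_1\cdots p_{i-1}$, the rotation $\gamma_i$ is uniform on $\Gamma_{p_i}$ and independent of $(\mu_0\bmod q_0,\gamma_1,\dots,\gamma_{i-1})$. The same holds if all the steps are taken independently from $\mu_0$.
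\end{lemma}
\begin{proof}
By Theorem \ref{duke}, the law of $\mu_0$ modulo $q$ is at most twice the uniform law on the solutions modulo $q$. Start instead from this uniform law. If $p_i\nmid q_0p_1\cdots p_{i-1}$, then $\mu_0$ modulo $p_i$ is independent of the earlier data, by the Chinese remainder theorem. The earlier rotations permute the solutions modulo $p_i$. Finally, all isotropic lines are orthogonal to the same number of solutions, since $SO_3(\Z/p_i\Z)$ permutes these lines transitively.
\end{proof}

\section{The proof of Theorem \ref{main}}\label{secmain}
In this section we assume the following estimate, which is proved in Section \ref{secamp}.

\begin{prop}\label{amp}
There is an absolute $\kappa_1>0$ with the following property. Let $q_0\le D^{1/800}$ be coprime to $2m$, and let $D^{-1/10^5}\le\eta\le(\log m)^{-20}$. Let $\mathcal A$ be a finite set and
\[
F(\mu)=\E_{a\in\mathcal A}\,c_a(\mu)\,e\big(x_a(\mu)\cdot\mu\big)\qquad(\mu\in\cE),
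\]
where $|c_a(\mu)|\le1$, and both $c_a(\mu)\in\mathbb C$ and $x_a(\mu)\in\R^3$ depend only on $a$ and on $\mu$ modulo $q_0$. Suppose that for every $\mu\in\cE$,
\begin{equation}\label{amphyp}
\E_{a,b\in\mathcal A}\,|c_a(\mu)c_b(\mu)|\,\one\big\{H(x_a(\mu)-x_b(\mu))\le D\big\}\le\eta.
\end{equation}
Then $\E_{\mu\in\cE}|F(\mu)|^2\le\eta^{\kappa_1}$.
\end{prop}

\subsection{The minor arcs}
\begin{proof}[Proof of Proposition \ref{minor}]
By \eqref{majorbound} we may assume $H(x)>R^\delta>20D^6$. Let $u$ be given by Lemma \ref{axis} with $Y=D$. Put $Q=(\log m)^{20}$, and let $w$ be the largest integer with $(2Q)^w\le D^{1/800}$. Then $w\asymp\log\cL$. Choose distinct $p_1,\dots,p_w\in\cP(Q)$, and let $q_0$ be their product. Fix an ordering of each $\Gamma_{p_i}$.

Let $\mathcal A$ consist of the pairs $a=(I,(n_i))$ with $I\subseteq\{1,\dots,w\}$ and $(n_i)\in\{1,\dots,48\}^w$. Starting from $\mu$, run through $i\in I$ in increasing order, and at the prime $p_i$ apply the $n_i$-th available rotation. Let $\gamma_a(\mu)$ be the product of these rotations. It depends only on $a$ and on $\mu$ modulo $q_0$. For random $a$ and $\mu$, the point $\gamma_a(\mu)\mu$ is uniform on $\cE$. With $x_a(\mu)=\gamma_a(\mu)^{-1}x$, we obtain
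\[
r(x)=\E_\mu\E_a\,e\big(x_a(\mu)\cdot\mu\big).
\]

Put $c_a(\mu)=0$ if $\gamma_a(\mu)^{-1}u$ is $p_i$-integral for at least $w/10$ indices $i\in I$. Otherwise put $c_a(\mu)=1$. For fixed $I$, the vector $\gamma_a(\mu)^{-1}u$ is obtained by applying the rotations of the reversed walk to $u$. Rotations at the other primes lie in $SO_3(\Z_{p_i})$, so $p_i$-integrality is decided at the $p_i$-step, which acts on a $p_i$-adically primitive vector. By \eqref{48} and Lemma \ref{fresh}, the probability that $c_a(\mu)=0$ is at most
\[
2\cdot2^w(2/Q)^{w/10}\le e^{-w}.
\]
Hence the function $F$ of Proposition \ref{amp} satisfies $|r(x)-\E F|\le e^{-w}$.

Suppose that $c_a(\mu)=c_b(\mu)=1$ and $H(x_a(\mu)-x_b(\mu))\le D$. Lemma \ref{axis} gives $\gamma_a(\mu)^{-1}u=\gamma_b(\mu)^{-1}u$. This vector is $p_i$-integral for every $i$ in the symmetric difference of the two index sets, so the symmetric difference has fewer than $w/5$ elements. By Hoeffding's inequality, this happens for a proportion at most $e^{-w/6}$ of the pairs $(a,b)$. Proposition \ref{amp} with $\eta=e^{-w/6}$ now gives
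\[
|r(x)|\le e^{-\kappa_1w/12}+e^{-w}\ll\cL^{-c}.\qedhere
\]
\end{proof}

\subsection{Large values}
\begin{proof}[Proof of Proposition \ref{large}]
Write $f(x)=\E_\mu\,a_\mu e(\mu\cdot x)$, so that $\E|a_\mu|^2=1$. Let $X$ be a maximal $1/R$-separated subset of $\{|f|\ge\lambda\}$. It suffices to show that $|X|\ll\lambda^{-C_0}$. Choose unimodular $c_x$ with $c_xf(x)=|f(x)|$. For nonempty $X'\subseteq X$, put $F(\mu)=\E_{x\in X'}c_xe(x\cdot\mu)$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{HM}
\lambda^2\le\E|F|^2\le\E_{x,x'\in X'}|r(x-x')|.
\end{equation}

First take $X'=\{x\in X:H(x-x_0)\le D\}$ for some $x_0\in X$. All differences have height at most $D^2$. By \eqref{Hcount} and \eqref{majorbound}, the right side of \eqref{HM} is $O(Y^4/|X'|+Y^{-1/3})$ for any $Y\ge1$. Taking $Y=|X'|^{1/5}$, we find $|X'|\ll\lambda^{-30}$.

A greedy choice now gives a set $X'\subseteq X$ of size $L\gg\lambda^{30}|X|$ whose nonzero differences all have height greater than $D$. If $L\le(\log m)^{20}$, then \eqref{HM} and Proposition \ref{minor} give
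\[
\lambda^2\ll L^{-1}+D^{-1/3}+\cL^{-c}\ll L^{-1}.
\]
Otherwise we apply Proposition \ref{amp} with $q_0=1$ and $\eta=\max(L^{-1},D^{-1/10^5})$. Since $L\ll R^3$, it gives $\lambda^2\ll L^{-c'}$ for an absolute $c'>0$. In both cases $|X|\ll\lambda^{-C_0}$.
\end{proof}

\subsection{Long correlations}
\begin{proof}[Proof of Theorem \ref{main}]
Take $\ell_0\ge\max(2p_0,15)$. The number of representations of $h$ is
\[
\cN^\ell\int_{\T^3}r(x)^\ell e(-h\cdot x)\,dx.
\]
Let $\mathfrak M$ be the disjoint union of the balls $b/g+\mathbb B(D/R)$ over reduced fractions with $g\le D$. Outside $\mathfrak M$ we have $H(x)>D$. By Proposition \ref{minor} and Theorem \ref{Lp},
\[
\int_{\T^3\setminus\mathfrak M}|r|^\ell\ll\cL^{-c}\int_{\T^3}|r|^{p_0}\ll\cL^{-c}R^{-3}.
\]
The set $\mathfrak M$ has measure $O(D^7R^{-3})$, so inserting \eqref{major} there costs $O(D^{-1}R^{-3})$. By \eqref{gauss}, completing the sum over $b/g$ and the integral over $\beta$ costs the same. This proves the asymptotic formula.

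Now assume \eqref{parity}, and consider first the terms of $\mathfrak S_\ell(m,h)$ with $2x=0$. If $m\equiv3\pmod8$, then $\sigma_m(\,\cdot\,;2)$ is the point mass at $(1,1,1)$, and these terms add up to $8$. Otherwise $\widehat\sigma_m$ equals $1$ at the origin, $(-1)^m$ at $(\frac12,\frac12,\frac12)$, and $\pm\frac13$ at the other six points. The terms then add up to $2+O(3^{-\ell})$.

Next let $x$ have denominator $g\ge3$. The support of $\sigma_m(\,\cdot\,;g)$ contains a primitive class $a$, and is invariant under permutations and sign changes of the coordinates. If $|\widehat\sigma_m(x)|=1$, then $2a_ix_j\in\Z$ for all $i,j$, which forces $2x=0$. Hence $|\widehat\sigma_m(x)|<1$. For each $g$ there are only finitely many possible measures $\sigma_m(\,\cdot\,;g)$. In view of \eqref{gauss}, the total contribution of $g\ge3$ tends to zero as $\ell\to\infty$, uniformly in $m$ and $h$. It remains to enlarge $\ell_0$.
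\end{proof}

\begin{proof}[Proof of Corollary \ref{longcor}]
For $h=0$, condition \eqref{parity} says that $\ell m$ is even. A degenerate correlation splits into correlations of lengths $j$ and $\ell-j$, with $2\le j\le\ell/2$. Trivially $|\mathcal C_m(j)|\le\cN^{j-1}$, and Theorem \ref{Lp} gives $|\mathcal C_m(\ell-j)|\ll\cN^{\ell-j}R^{-3}$. So there are only $O(\cN^{\ell-1}R^{-3})$ degenerate correlations.
\end{proof}

\section{Proof of Proposition \ref{amp}}\label{secamp}
\subsection{A single residue class}
For a residue class $\tau$ modulo $q$, write $\cE_\tau=\cE\cap\tau$. The next lemma is proved in Section \ref{secgeo}. It is essential that it loses no power of $q$.

\begin{lemma}\label{class}
There is an absolute $\kappa\in(0,1)$ with the following property. Let $q\le D$ be coprime to $2m$, and let $\tau$ be a class modulo $q$ that meets $\cE$. For a finite family of $x_a\in\R^3$ and $|c_a|\le1$, put
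\[
P=\E_{a,b}\,|c_ac_b|\,\one\big\{x_a-x_b\in q^{-2}\Z^3+\mathbb B(2/R)\big\}.
\]
Then
\[
\E_{\mu\in\cE_\tau}\big|\E_a\,c_ae(x_a\cdot\mu)\big|^2\ll R^\eps P^\kappa+R^{-1/5}.
\]
\end{lemma}

\subsection{Links between points of large height}
The following lemma will control $P$ along a walk.

\begin{lemma}\label{links}
Let $p$ be a prime and $q$ an integer with $10^8\le p\le q$. Let $\mathcal S,\mathcal S'\subset\R^3$ be finite. Suppose that $|\mathcal S|\le q^3$ and that $H(s)>q^{109}$ for all $s\in\mathcal S$. Call $(s,\gamma,s')\in\mathcal S\times\Gamma_p\times\mathcal S'$ a \emph{link} if
\[
\gamma s-s'\in q^{-3}\Z^3+\mathbb B(2/R).
\]
Then there are sets $\Sigma(s),\Sigma'(s')\subseteq\Gamma_p$, each of size at most $p^{1/2}$, such that $\gamma\in\Sigma(s)\cup\Sigma'(s')$ for every link.
\end{lemma}
\begin{proof}
Regard the links as labelled edges of a bipartite graph. If the edges at a vertex carry at most $p^{1/2}$ distinct labels, assign those labels to the vertex and delete it. We are done if repeating this deletes every vertex. Otherwise we reach a nonempty graph in which each vertex sees more than $p^{1/2}$ labels.

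Fix $s\in\mathcal S$ in this graph. Let $u$ be given by Lemma \ref{axis} for $x=s$ and $Y=q^{18}$. Let $J$ be the least integer with $p^{J/2}>q^3$, so that $p^{2J}\le q^{14}$. We consider paths of length $2J$ from $s$. An edge labelled $\gamma$ applies the rotation $\gamma$ when it is crossed from $\mathcal S$ to $\mathcal S'$, and $\gamma^{-1}$ in the other direction. If $\alpha$ is the product of the rotations along a path, its endpoint lies in
\begin{equation}\label{endpoint}
\alpha s+p^{-2J}q^{-3}\Z^3+\mathbb B(4J/R).
\end{equation}

Let $\alpha_1,\dots,\alpha_{2J}$ be the successive rotations, and put $u_0=u$ and $u_i=p\alpha_iu_{i-1}$. By \eqref{48}, each step has at least $p^{1/2}-48$ choices of $\alpha_i$ that keep $u_i$ in $\Z^3\setminus p\Z^3$. Conversely $\alpha_i^{-1}u_i$ is integral, so $u_i$ determines $\alpha_i$, and hence $u_{i-1}$, up to $48$ choices. The number of distinct vectors $\alpha u$ is therefore at least
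\[
\Big(\frac{p^{1/2}-48}{48}\Big)^{2J}\ge p^{J/2}>|\mathcal S|.
\]
So there are two paths with the same endpoint and with $\alpha u\ne\alpha'u$. By \eqref{endpoint},
\[
H(\alpha s-\alpha's)\le q^{17}(1+8J)\le q^{18}.
\]
This contradicts Lemma \ref{axis}.
\end{proof}

\subsection{The tensor power argument}
\begin{proof}[Proof of Proposition \ref{amp} assuming Lemma \ref{class}]
Put $Q=1/\eta$, and let $\cP$ be the set of primes in $\cP(Q)$ that do not divide $q_0$. By \eqref{split}, $|\cP|\ge Q/(4\log Q)$. Let $n$ be the largest integer with $(2Q)^{2n}\le D^{1/800}$. Then
\begin{equation}\label{nsize}
20\le n\le\log m,\qquad D^{1/2000}\le Q^n\le D.
\end{equation}
Choose $p_1,\dots,p_{2n}$ independently and uniformly from $\cP$, and run the associated walk $\mu_0,\dots,\mu_{2n}$. Write
\[
q=q_0p_1\cdots p_{2n}\le D^{1/400},\qquad\gamma_{[i]}=\gamma_i\cdots\gamma_1,
\]
with $\gamma_{[0]}$ the identity. Put $G=|F|^2$ and $\theta=\E G$, and assume $\theta>0$. We compare two bounds for
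\[
\Pi=\E\prod_{j=0}^nG(\mu_{2j}).
\]

{\bf A lower bound for $\Pi$.} Let $M$ be the Markov operator of one step with a random prime. It is self-adjoint for the uniform probability measure on $\cE$. Hence the operator $A=\sqrt G\,M^2\sqrt G$ is positive semidefinite, and
\[
\Pi=\langle A^n\sqrt G,\sqrt G\rangle,\qquad\langle A\sqrt G,\sqrt G\rangle=\|MG\|_2^2\ge\theta^2.
\]
Since $\|\sqrt G\|_2^2=\theta$, Jensen's inequality for the spectral measure gives
\begin{equation}\label{lower}
\Pi\ge\theta^{n+1}.
\end{equation}

{\bf An upper bound for $\Pi$.} Condition on the primes, the rotations and the class $\tau$ of $\mu_0$ modulo $q$. Then $\mu_0$ is uniform on $\cE_\tau$, and every $\mu_i$ is determined modulo $q_0$. The product $\prod_jF(\mu_{2j})$ is a function of $\mu_0$ of the form treated in Lemma \ref{class}. Its index set is $\mathcal A^{n+1}$, and its frequencies are $\sum_j\gamma_{[2j]}^{-1}x_{a_j}(\mu_{2j})$. By that lemma and concavity,
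\begin{equation}\label{upper}
\Pi\ll R^\eps\,\overline P^{\,\kappa}+R^{-1/5},
\end{equation}
where $\overline P$ is the expectation of $P$. Explicitly, choose $a_j,b_j\in\mathcal A$ independently at random, and put $y_j=x_{a_j}(\mu_{2j})-x_{b_j}(\mu_{2j})$. Then $\overline P$ is the probability of the event
\begin{equation}\label{collision}
\sum_{j=0}^n\gamma_{[2j]}^{-1}y_j\in q^{-2}\Z^3+\mathbb B(2/R),
\end{equation}
counted with the weight $\prod_j|c_{a_j}(\mu_{2j})c_{b_j}(\mu_{2j})|\le1$.

{\bf A bound for $\overline P$.} Call $j\in\{1,\dots,n-1\}$ \emph{good} if $H(y_j)>D$ and each of $p_{2j},p_{2j+1}$ occurs only once in the list of primes. Suppose that fewer than $n/2$ indices are good. Then either $H(y_j)\le D$ for at least $n/5$ indices, or at least $n/10$ primes in the list repeat an earlier one. Given the walk, the pairs $(a_j,b_j)$ are independent and \eqref{amphyp} applies to each. The contribution of this case to $\overline P$ is therefore at most
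\begin{equation}\label{few}
2^n\eta^{n/5}+4^n(2n/|\cP|)^{n/10}\le2\cdot4^nQ^{-n/20}.
\end{equation}

For the remaining case, fix the primes and all the $a_j,b_j$, and let the walk vary. For $1\le i\le2n$ define
\[
s_i=\gamma_{[i-1]}\sum_{2j<i}\gamma_{[2j]}^{-1}y_j,\qquad
s_i'=-\gamma_{[i]}\sum_{2j\ge i}\gamma_{[2j]}^{-1}y_j.
\]
The vector $s_i$ is determined by $\mu_0$ modulo $q_0$ and $\gamma_1,\dots,\gamma_{i-1}$. In particular it takes at most $q^3$ values. The vector $s_i'$ is determined by $\mu_{2n}$ modulo $q_0$ and $\gamma_{i+1},\dots,\gamma_{2n}$.

Apply Lemma \ref{links} with $p=p_i$. For $\mathcal S$ take the possible values of $s_i$ of height greater than $q^{109}$, and for $\mathcal S'$ take all possible values of $s_i'$. This gives sets $\Sigma_i(s)$ and $\Sigma_i'(s')$. We put $\Sigma_i(s)=\emptyset$ for the other values of $s$.

Suppose that \eqref{collision} holds. Multiplying it by $\gamma_{[i]}$ gives
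\[
\gamma_is_i-s_i'\in q^{-3}\Z^3+\mathbb B(2/R)\qquad\text{for every }i.
\]
Also $y_j=s_{2j+1}-\gamma_{2j}s_{2j}$. If $j$ is good, \eqref{Hmult} shows that $H(s_i)>(D/2Q)^{1/2}>q^{109}$ for $i=2j$ or $i=2j+1$. For this $i$ we have
\[
\gamma_i\in\Sigma_i(s_i)\qquad\text{or}\qquad\gamma_i\in\Sigma_i'(s_i').
\]
If at least $n/2$ indices are good, one of these alternatives thus holds at $n/4$ or more steps whose primes occur only once.

Under the comparison law of Lemma \ref{fresh}, the first alternative has probability at most $p_i^{1/2}/|\Gamma_{p_i}|\le Q^{-1/2}$ at each such step, conditionally on the earlier data. There are at most $4^n$ sets of steps. So the first alternative holds at $n/4$ or more of these steps with probability at most $2\cdot4^nQ^{-n/8}$. The same argument for the reversed walk bounds the second alternative. Together with \eqref{few}, this gives
\[
\overline P\le6\cdot4^nQ^{-n/20}\le Q^{-n/30}.
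\]

By \eqref{nsize}, $Q^n$ is at least a fixed positive power of $R$. We may therefore fix an absolute $\eps>0$ for which \eqref{upper} gives $\Pi\le Q^{-\kappa n/40}$. Comparing with \eqref{lower}, we obtain $\theta\le Q^{-\kappa/50}$. This is the proposition with $\kappa_1=\kappa/50$.
\end{proof}

\section{Closed geodesics: proof of Lemma \ref{class}}\label{secgeo}
\subsection{Preparatory results}
The following counting theorem is deduced from Vojta's inequality in Appendix \ref{sectangent}.

\begin{thm}\label{tangent}
Let $f_1,f_2,\ldots\in\Q[X_1,\dots,X_n]$ have degree at most $d$, and let $B\ge1$. Let $A$ be a set of their common zeros in $\Z^n\cap[-B,B]^n$. For $x\in A$ put
\[
\Theta(x)=\#\{t\in\Z^n\cap[-B,B]^n:\nabla f_i(x)\cdot t=0\text{ for all }i\}.
\]
Then
\[
|A|^2\ll_{n,d,\eps}B^\eps\sum_{x\in A}\big(B+\Theta(x)\big).
\]
\end{thm}

Each $\mu\in\cE$ defines a closed geodesic $\R\mu+\Z^3$ in $\T^3$. We show next that few of these geodesics pass near a point of large height. In this section we put $Q=D^{1000}$.

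\begin{lemma}\label{tubes}
Let $H(v)>Q^{11}$. The proportion of $\mu\in\cE$ with $\operatorname{dist}(v,\R\mu+\Z^3)\le D^2/R$ is $O(Q^{-1/45})$.
\end{lemma}
\begin{proof}
We first claim that a linear hyperplane in the space of $3\times3$ matrices contains $O(p^{4/5})$ elements of $\Gamma_p$. The corresponding quaternions $z\in\Z^4$ lie on one of the spheres $|z|^2=p,2p,4p$. They are also zeros of a quadratic form, which is nonzero because $SO_3(\R)$ spans the space of matrices. So they lie on complex surfaces of degree at most $4$. A plane contained in one of these spheres has at most one real point. Every other component has $O\big((p^{1/2})^{3/2+\eps}\big)$ integer points, by Pila's theorem \cite{Pi}. This proves the claim.

Let $A$ be the set of $\mu$ in the lemma, and let $\rho$ be its proportion. Choose $\mu\in\cE$ and $p_1,\dots,p_9\in\cP(Q)$ independently at random, and take independent $p_i$-steps $\gamma_i$ from $\mu$. By H\"older's inequality, all nine points $\gamma_i\mu$ lie in $A$ with probability at least $\rho^9$. Two of the primes coincide with probability $O(\log Q/Q)$. By the claim and Lemma \ref{fresh}, the matrices $\gamma_i$ are therefore linearly dependent with probability $O(Q^{-1/5})$.

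Suppose they are independent and all $\gamma_i\mu$ lie in $A$. Let $t$ be a shortest nonzero vector of $T_\mu$. It is primitive, and $|t|\le2R^{1/2}$. Since $p_i\gamma_it\in T_{\gamma_i\mu}$, we have
\[
\|v\cdot p_i\gamma_it\|\le2QD^2|t|/R\qquad(1\le i\le9).
\]
The nine integer matrices $p_i\gamma_i$ have entries $O(Q)$. By Cramer's rule there are integers $1\le\Delta\ll Q^9$ and $z_{ab}$ with
\begin{equation}\label{cramer}
|\Delta v_at_b-z_{ab}|\ll Q^9D^2|t|/R\qquad(1\le a,b\le3).
\end{equation}
For each $a$, the three points $(t_b,z_{ab})$ lie in a symmetric parallelogram of area $O(Q^{10})$ that depends only on $\Delta v_a$.

Suppose that for each $a$ these three points lie on a line through the origin. As $t$ is primitive, $z_{ab}=z_at_b$ for some integers $z_a$. Then \eqref{cramer} gives $\|\Delta v\|\ll Q^{10}/R$, so $H(v)\ll Q^{10}$, a contradiction. Hence one of the parallelograms contains two independent lattice points, and so it contains only $O(Q^{10})$ lattice points.

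This leaves $O(Q^{30})$ choices of $t$ for each $\Delta$, and $O(R^\eps)$ choices of $\mu$ for each $t$. We conclude that $\rho^9\ll Q^{-1/5}+Q^{39}R^\eps/\cN\ll Q^{-1/5}$.
\end{proof}

\subsection{A moment estimate}
Fix $q$ and $\tau$ as in Lemma \ref{class}. By Theorem \ref{duke}, $|\cE_\tau|=R^{1+o(1)}/q^2$. Let $\cE_\tau'$ be the set of $\mu\in\cE_\tau$ for which $T_\mu$ has no nonzero vector shorter than $R^{1/4}$. Each short vector is orthogonal to $O(R^\eps)$ points of $\cE$, so
\begin{equation}\label{balanced}
|\cE_\tau\setminus\cE_\tau'|\ll R^{3/4+\eps}\ll R^{-1/5}|\cE_\tau|.
\end{equation}
The dual of a plane lattice of covolume $R$ is a rotated copy scaled by $1/R$. For $\mu\in\cE_\tau'$, the nonzero vectors of $\pi_\mu\Z^3$ therefore have length at least $R^{-3/4}$. Put
\[
r_\tau(x)=\frac1{|\cE_\tau|}\sum_{\mu\in\cE_\tau'}e(\mu\cdot x),\qquad k=\lceil10^5/\delta\rceil.
\]

\begin{lemma}\label{moment}
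We have $\int_{\T^3}|r_\tau|^{2k}\ll q^4R^{-3+\eps}$.
\end{lemma}
\begin{proof}
Let $\nu(h)$ be the number of $k$-tuples from $\cE_\tau'$ with sum $h$. Fix $\mu_*\in\cE_\tau$, and write $\mu_i=\mu_*+qy_i$ with $|y_i|\le B:=2R/q$. For each $h$, apply Theorem \ref{tangent} in the variables $y_i$ to the equations $|\mu_i|^2=m$ and $\sum\mu_i=h$. The tangent vectors are the tuples $(t_i)$ with $t_i\in T_{\mu_i}$ and $\sum t_i=0$. We detect their sum by an integral over $\T^3$ and add over $h$. This gives
\begin{equation}\label{sqfn}
|\cE_\tau|^{2k}\int_{\T^3}|r_\tau|^{2k}=\sum_h\nu(h)^2
\ll R^\eps\Big(B|\cE_\tau|^k+\int_{\T^3}\Big(\sum_{\mu\in\cE_\tau'}\phi_\mu(v)\Big)^kdv\Big),
\end{equation}
where, by Poisson summation,
\[
\phi_\mu(v):=\sum_{t\in T_\mu}e^{-\pi|t|^2/B^2}e(t\cdot v)
=\frac{B^2}R\sum_{z\in\pi_\mu\Z^3}e^{-\pi B^2|\pi_\mu v-z|^2}.
\]
Put $\omega=qR^{\eps-1}$, and let $\mathcal T_\mu$ be the $\omega$-neighbourhood of $\R\mu+\Z^3$. Then
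\[
0\le\phi_\mu\ll Rq^{-2}\big(\one_{\mathcal T_\mu}+R^{-100}\big).
\]
The first term on the right of \eqref{sqfn} is negligible. So it suffices to prove
\begin{equation}\label{kakeya}
\int_{\T^3}\rho(v)^k\,dv\ll q^4R^{-3+\eps},\qquad\text{where }\rho(v)=\frac{\#\{\mu\in\cE_\tau':v\in\mathcal T_\mu\}}{|\cE_\tau|}.
\end{equation}

Put $Y=Q^{11}$. If $H(v)>Y$, Lemma \ref{tubes} gives $\rho(v)\ll D^3Q^{-1/45}\le D^{-10}$. Then $\rho(v)^k\ll R^{-10}$, which is acceptable.

Otherwise $v=b/g+\beta$, with $b/g$ reduced, $g\le Y$ and $|\beta|\le Y/R$. Suppose $v\in\mathcal T_\mu$. The point $\pi_\mu(b/g)$ lies within $\omega+Y/R$ of $\pi_\mu\Z^3$. It also belongs to $g^{-1}\pi_\mu\Z^3$, whose points are at least $R^{-3/4}/Y$ apart. So it belongs to $\pi_\mu\Z^3$. It follows that
\[
\mu\equiv jb\pmod g\ \text{ for a unit }j,\qquad|\pi_\mu\beta|\le\omega.
\]

Write $g=dg'$ with $d=(g,q)$. Since $m$ is squarefree, the congruence $j^2|b|^2\equiv m\pmod g$ has $O(R^\eps(g,m))$ unit solutions. Also $(g,m)\le g'$, because $(q,m)=1$. Each $j$ confines $\mu\in\cE_\tau$ to one class modulo $qg'$. The condition on $\beta$ confines $\mu/R$ to two caps of radius $O(\min(1,\omega/|\beta|))$. We have $qg'\le DY\le R^\delta$ and $\omega/|\beta|\ge1/Y$. Applying Theorem \ref{duke} to a Lipschitz majorant of the caps, we obtain
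\[
\rho(v)\ll R^\eps\,g'^{-1}\min(1,\omega/|\beta|)^2.
\]
Moreover $\rho(v)=0$ unless $b$ is a multiple of $\mu_*$ modulo $d$. This leaves at most $dg'^3$ classes $b$ modulo $g$. As $\rho^k\le\rho^5$, the points of height at most $Y$ contribute
\[
\ll R^\eps\omega^3\sum_{d\mid q}\sum_{g'\ge1}dg'^{-2}\ll q^4R^{-3+\eps}
\]
to the integral in \eqref{kakeya}.
\end{proof}

\subsection{Proof of Lemma \ref{class}}
\begin{proof}[Proof of Lemma \ref{class}]
If $\mu_*+qy\in\cE$, then $2\mu_*\cdot y+q|y|^2=0$, so $q\mid\mu_*\cdot y$. Hence $|r_\tau|$ is invariant under translation by the lattice
\[
\Lambda=q^{-1}\Z^3+\Z q^{-2}\mu_*,
\]
in which $\Z^3$ has index $q^4$. If $|r_\tau(x)|\ge\lambda$, then $|r_\tau|\ge\lambda/2$ on $x+\Lambda+\mathbb B(\lambda/(13R))$. This set has measure $\gg q^4\lambda^3R^{-3}$ in $\T^3$. Two such sets are disjoint if the difference of their centres is outside
\[
U=q^{-2}\Z^3+\mathbb B(1/R).
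\]
By Lemma \ref{moment}, the set $\{|r_\tau|\ge\lambda\}$ is therefore covered by $O(R^\eps\lambda^{-2k-3})$ translates of $U$. Each translate $U'$ satisfies $\E_a|c_a|\one\{x_a\in U'\}\le P^{1/2}$. Using \eqref{balanced}, we find
\begin{align*}
\E_{\mu\in\cE_\tau}\big|\E_ac_ae(x_a\cdot\mu)\big|^2
&\le\E_{a,b}|c_ac_b|\,|r_\tau(x_a-x_b)|+O(R^{-1/5})\\
&\ll\lambda+R^\eps\lambda^{-2k-3}P^{1/2}+R^{-1/5}.
\end{align*}
If $P=0$ then every $c_a$ vanishes. Otherwise take $\lambda=P^\kappa$ with $\kappa=1/(4k+8)$.
\end{proof}

\appendix
\section{The tangent bound: proof of Theorem \ref{tangent}}\label{sectangent}
We need only the following case of Vojta's inequality. It is the case of empty boundary and rational points of \cite[Theorem A]{O2}; see also \cite[Theorem $\mathrm V_0$]{ZZ}.

\begin{thm}[OpenAI]\label{vojta}
Let $X$ be a smooth, geometrically integral projective variety over $\Q$, with canonical bundle $K_X$ and an ample line bundle $\mathcal H$. For every $\eps>0$ there is a proper closed subset $Z\subset X$ such that
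\[
h_{K_X}(P)\le\eps h_{\mathcal H}(P)+O_{X,\mathcal H,\eps}(1)\qquad\text{for all }P\in X(\Q)\setminus Z.
\]
\end{thm}

Below, $W$ denotes a closed subset of affine $n$-space that is defined and irreducible over $\Q$. It has \emph{complexity at most $d$} if its ideal is generated in degree at most $d$. A closed set defined by polynomials of bounded degree has a bounded number of components, each of bounded complexity \cite{DS}.

Let $W$ have dimension $j\ge2$, and let $x$ be a smooth integer point of $W$. We write $T_x$ for the lattice of integer vectors tangent to $W$ at $x$, and $\det T_x$ for its covolume. A {\bf test} is a pair $L=(L_1,L_2)$ of integer polynomials of degree at most one. The point $x$ {\bf passes} $L$ at a prime $p$ if $p$ divides $L_1(x)$ and $L_2(x)$, and the linear parts of $L_1,L_2$ are independent on $T_x/pT_x$.

The first lemma says that points passing many tests lie on a proper subvariety. The second says that a large set has a subset that passes a random test and does not concentrate on any such subvariety.

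\begin{lemma}\label{tests}
Given $n,d,s_0$ and $\eta>0$, there is $d'$ with the following property. Let $W$ have complexity at most $d$ and dimension $j\ge2$, and let $B$ be a positive integer. Let $L^{(1)},\dots,L^{(s)}$, with $s\le s_0$, be tests with coefficients in $[-B,B]$. Let $A$ be a set of smooth integer points of $W$ in $[-B,B]^n$. Suppose that for each $x\in A$ there are distinct primes $p_1(x),\dots,p_s(x)$ such that $x$ passes $L^{(i)}$ at $p_i(x)$, and
\begin{equation}\label{excess}
p_1(x)\cdots p_s(x)\det T_x\ge B^{j+\eta}.
\end{equation}
Then $A$ lies on a hypersurface of degree at most $d'$ that does not contain $W$.
\end{lemma}
\begin{proof}
Suppose not. For each $\nu$ we then have data $B_\nu,W_\nu,A_\nu$ and tests, such that every polynomial of degree at most $\nu$ vanishing on $A_\nu$ vanishes on $W_\nu$. In particular $B_\nu\to\infty$. We may assume that $j$ and $s$ are constant. Take ultraproducts along a non-principal ultrafilter, and denote them by dropping the index $\nu$. Let $K$ be the ultrapower of $\Q$, so that $A\subset K^n$.

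{\bf A generic point.} A polynomial in $K[X_1,\dots,X_n]$ vanishes on $A$ exactly when almost all its components vanish on $W_\nu$. So the ideal $\mathfrak I$ of $A$ is prime. At every point of $A$ the gradients of its elements span a space of dimension $n-j$. Hence the zero set of $\mathfrak I$ has dimension $j$.

Let $\mathfrak I$ be generated in degree at most $d_0$. Choose finitely many points of $A$ such that every polynomial of degree at most $d_0$ vanishing at them lies in $\mathfrak I$. Let $K_0$ be the field generated by their coordinates, by $B$ and by the coefficients of the tests. Then $\mathfrak I$ has generators over $K_0$. Among the listed generators of $K_0$, choose a transcendence basis $u_1,\dots,u_e$. Their components are integers of size at most $B_\nu$.

Fix an integer $k\ge(2e+1)/\eta$. Ultraproducts are countably saturated. So for every countable subfield $K'\subset K$ there is a point of $A$ at which no polynomial over $K'$ vanishes, other than those in $\mathfrak I$. Choose such points $x^{(1)},\dots,x^{(k)}$ successively, so that
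\[
K_1=K_0(x^{(1)},\dots,x^{(k)})
\]
has transcendence degree $e+kj$. The polynomials in the tests are not in $\mathfrak I$, so they do not vanish at these points.

By resolution of singularities, $K_1$ has a smooth projective model $X$ over $\Q$ on which the following functions are morphisms to $\mathbb P^1$:
\[
u_i,\qquad x_i^{(a)},\qquad x_i^{(a)}/B,\qquad L_1(x^{(a)}),\qquad L_2(x^{(a)}),\qquad\big(L_2(x^{(a)})/L_1(x^{(a)})\big)^{\pm1}.
\]
Here $L$ runs through the tests. Since $\Q$ is algebraically closed in $K$, the variety $X$ is geometrically integral.

The inclusion $K_1\subset K$ gives points $P_\nu\in X(\Q)$. For almost all $\nu$, the point $P_\nu$ avoids any given proper closed subset, and any given element of $K_1$ takes its $\nu$-th component as its value at $P_\nu$. The projective coordinates of $P_\nu$ are fixed rational functions of integers of size at most $B_\nu$. So $h_{\mathcal H}(P_\nu)\ll\log B_\nu$, and Theorem \ref{vojta} gives
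\begin{equation}\label{hupper}
h_{K_X}(P_\nu)\le\tfrac12\log B_\nu\qquad\text{for almost all }\nu.
\end{equation}

{\bf The canonical height.} We now work at $P=P_\nu$ and suppress $\nu$. Fix an adelic metric on $K_X$. For any nonzero rational vector $\omega$ in its fibre at $P$, we have $h_{K_X}(P)=-\sum_v\log\|\omega\|_v+O(1)$. If $g_1,\dots,g_{e+kj}$ are among the morphisms listed above, pull-back is a morphism of line bundles $\bigotimes g_i^*\Omega^1_{\mathbb P^1}\to K_X$. Hence
\begin{equation}\label{formbound}
\|dg_1\wedge\dots\wedge dg_{e+kj}\|_v\le C_v\prod_i\max(1,|g_i(P)|_v)^2,
\end{equation}
where $C_v$ is independent of $P$ and equals $1$ for all but finitely many places $v$.

The differentials of elements of $K_0$ lie in the span of the $du_i$. Modulo this span, the $dx_i^{(a)}$ generate the cotangent space, and they satisfy the linear equations of the tangent spaces of $W$. By counting dimensions, the quotient is $\bigoplus_a\operatorname{Hom}(T_{x^{(a)}},\Q)$ for almost all $\nu$. Let $\omega_a$ generate $\bigwedge^j\operatorname{Hom}(T_{x^{(a)}},\Z)$, and take
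\[
\omega=du_1\wedge\dots\wedge du_e\wedge\omega_1\wedge\dots\wedge\omega_k.
\]

Let $p$ be a prime. The lattice $T_{x^{(a)}}$ is primitive, so $\omega_a$ is a $p$-adic unit times a wedge of $j$ of the $dx_i^{(a)}$. If $x^{(a)}$ passes $L$ at $p$, we can use $dL_1\wedge dL_2$ and $j-2$ of the $dx_i^{(a)}$ instead. By symmetry we may assume $|L_2|_p\le|L_1|_p\le1/p$ at $x^{(a)}$. The identity
\[
dL_1\wedge dL_2=L_1\,dL_1\wedge d(L_2/L_1)
\]
then gains a factor $1/p$ in \eqref{formbound}. Thus
\[
\prod_p\|\omega\|_p\ll\prod_{a=1}^k\prod_{i=1}^sp_i(x^{(a)})^{-1}.
\]

At the real place, use the largest minor of a basis of $T_{x^{(a)}}$. It expresses $\omega_a$ as $O(B^j/\det T_{x^{(a)}})$ times a wedge of $j$ of the $d(x_i^{(a)}/B)$. So \eqref{formbound} gives
\[
\|\omega\|_\infty\ll B^{2e}\prod_{a=1}^k\frac{B^j}{\det T_{x^{(a)}}}.
\]
By \eqref{excess}, $h_{K_X}(P)\ge(k\eta-2e)\log B-O(1)\ge\log B-O(1)$. This contradicts \eqref{hupper}.
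\end{proof}

Fix $d'$. For a nonempty finite set $A\subset W$, let $\rho(A)$ be the largest proportion of $A$ lying on a hypersurface of degree at most $d'$ that does not contain $W$.

\begin{lemma}\label{sample}
Fix $n,d,d'$ and $\eta>0$, and let $B$ be large. Let $W$ have complexity at most $d$ and dimension at least $2$. Let $Q$ be an integer with $B^\eta\le Q\le B^{1/3}$, and let $A$ be a set of at least $Q^{2n+2}$ smooth integer points of $W$ in $[-B,B]^n$. Then there are a test $L$ with coefficients in $[1,Q^3]$ and a set $A'\subseteq A$, such that each point of $A'$ passes $L$ at a prime in $(Q,2Q]$, and
\[
|A'|\gg\frac{|A|}{Q\log B},\qquad\rho(A')\ll\big(\rho(A)+Q^{-1}\big)\log^3B.
\]
\end{lemma}
\begin{proof}
Call $C\subseteq A$ a \emph{cell} if every hypersurface of degree at most $d'$ contains either all of $C$ or at most $|C|/Q^2$ of its points. Any $A_0\subseteq A$ contains a cell of size $\gg|A_0|Q^{-2n}$. To see this, start with $A_0\subset W$. If the current set is not a cell, intersect the current variety with an offending hypersurface, and pass to the component containing the most points. This lowers the dimension and keeps a proportion $\gg Q^{-2}$ of the points, so the process stops within $n$ steps. By repeated extraction, at least half of $A$ is covered by disjoint cells of size at least $Q$.

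Choose the coefficients of $L$ independently and uniformly from $\{1,\dots,Q^3\}$. They are equidistributed, up to a factor $1+O(1/Q)$, modulo any product of two primes in $(Q,2Q]$. A given point passes at a given prime in this range with probability $\asymp Q^{-2}$. It passes at two given primes with probability $O(Q^{-4})$. So it passes at some prime with probability $\asymp1/(Q\log Q)$.

Two distinct points both pass with probability $O(Q^{-2})$. Indeed, each pair of primes $p,p'$ contributes $O(Q^{-4})$, unless $p=p'$ divides the difference of the points. There are $O_\eta(1)$ such primes, and each contributes $O(Q^{-2})$.

Let $n_C$ be the number of points of a cell $C$ that pass. Then $\E n_C\gg|C|/(Q\log B)$ and $\E n_C^2\ll|C|^2/Q^2$. The values $n_C>|C|Q^{-1}\log^2B$ therefore contribute only $O(|C|/(Q\log^2B))$ to $\E n_C$. Let $A'$ consist of the passing points in the cells with $n_C\le|C|Q^{-1}\log^2B$. For some $L$ we have $|A'|\gg|A|/(Q\log B)$. If $Z$ is a hypersurface of degree at most $d'$, then separating the cells contained in $Z$ from the others gives
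\[
|A'\cap Z|\le|A\cap Z|\,Q^{-1}\log^2B+|A|\,Q^{-2}.
\]
The bound for $\rho(A')$ follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tangent}]
We may assume that $B$ is a large integer and $\eps\le1$. On at least half of $A$, the quantity $B+\Theta(x)$ is at most twice its mean. It is therefore enough to prove that
\begin{equation}\label{goal}
|A|\ll B^\eps\Theta_0\qquad\text{if }\Theta_0\ge B\text{ and }\Theta(x)\le\Theta_0\text{ on }A.
\end{equation}
Passing to components, we may assume $A\subset W$, where $W$ has bounded complexity and all the $f_i$ vanish on $W$. We prove \eqref{goal} by induction on $j=\dim W$, for all $\eps$ and all bounds on the complexity. If $j\le1$, then $|A|\ll B$.

Let $j\ge2$. By induction, a hypersurface of any fixed degree that does not contain $W$ contains $O(B^{\eps/2}\Theta_0)$ points of $A$. In particular we may discard the singular points of $W$. Suppose that $|A|\ge B^\eps\Theta_0$ after doing so. Then $\Theta_0\le(3B)^n$.

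Put $\eta=\eps/(2n+5)$, and let $s$ be the least integer with $B^{s\eta}\ge B^{2\eta}\Theta_0$. Then $s=O_{n,\eps}(1)$. Take $d'$ from Lemma \ref{tests}. For this $d'$ we have $\rho(A)\ll B^{-\eps/2}$.

Apply Lemma \ref{sample} successively with $Q=2^i\lceil B^\eta\rceil$ for $i=1,\dots,s$. Before each application the current set has size at least
\[
B^\eps\Theta_0\,B^{-(s-1)\eta-o(1)}\ge B^{\eps-2\eta-o(1)}\ge Q^{2n+2},
\]
so the lemma applies. We end with a nonempty set $A^*$ satisfying $\rho(A^*)\le B^{-\eta+o(1)}<1$. Each $x\in A^*$ passes the $s$ tests at distinct primes whose product is at least $B^{2\eta}\Theta_0$.

Every vector of $T_x$ is orthogonal to all the $\nabla f_i(x)$. By van der Corput's form of Minkowski's theorem, $B^j/\det T_x\ll\Theta(x)\le\Theta_0$. So \eqref{excess} holds on $A^*$, and Lemma \ref{tests} gives $\rho(A^*)=1$. This contradiction proves \eqref{goal}.
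\end{proof}

\end{document}
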